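\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\title[Subadditivity of the numerical dimension]
{On subadditivity and addition of the numerical dimension for K\"ahler fiber spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{say}[thm]{}
\numberwithin{equation}{section}

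\begin{document}

\begin{abstract}
We prove that the numerical dimension of adjoint $(1,1)$-classes is subadditive for fiber spaces of compact K\"ahler manifolds. The classes may be transcendental, and the boundary may be any closed positive current which is log canonical on one smooth fiber. The result comes from a sharp product inequality for positive intersection numbers. For log canonical pairs twisted by a nef class we obtain an equality: the numerical dimension of the total space is that of the fiber plus that of an explicit class on a model of the base.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the numerical form of Iitaka's subadditivity. Let $f:X\to Y$ be a fiber space of smooth projective varieties with sufficiently general fiber $F$. Let $D_X$ and $D_Y$ be simple normal crossing (snc) divisors with $\Supp f^*D_Y\subset D_X$. Building on \cite[V.4.1]{nakayama}, Fujino \cite[Theorem 1.3]{fujino} stated that
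\begin{equation}\label{eq-fujino}
\kappa_\sigma(K_X+D_X)\geq \kappa_\sigma(K_F+D_X|_F)+\kappa_\sigma(K_Y+D_Y).
\end{equation}
The proof used a growth estimate which Lesieutre \cite{lesieutre} showed to be false for $\mathbb R$-divisors, and weaker inequalities were established in \cite{fujino-cor}. Today \eqref{eq-fujino} follows from the subadditivity of $\kappa$, the existence of minimal models and the abundance theorem announced in \cite{oai-iitaka,oai-mm,oai-abundance}. The first and the last of these papers also treat K\"ahler pairs with rational boundary.

That route passes through pluricanonical sections. It is not available for transcendental classes, nor for twisted classes which fail to be abundant. We prove the inequality for all such classes, and then determine its defect. Since $\kappa_\sigma$ requires line bundles, we use the numerical dimension of \cite{bdpp},
$$
\nu(\xi)=\max\{k\mid \pp{\xi^k}\neq 0\},
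$$
where $\pp{\xi^k}$ is the positive product, and $\nu(\xi)=-\infty$ if $\xi$ is not pseudo-effective.

\begin{defn}\label{def-adj}
A {\em K\"ahler fiber space} is a surjective holomorphic map $f:X\to Y$ with connected fibers between connected compact K\"ahler manifolds. We put $n=\dim X$, $m=\dim Y$ and $d=n-m$. We fix K\"ahler forms $\omega$ on $X$ and $\eta$ on $Y$, and a reduced snc divisor $D_Y$ on $Y$, which may be zero. We put $R_f=f^*D_Y-(f^*D_Y)_{\red}$. A class $\alpha\in H^{1,1}(X,\mathbb R)$ is {\em adjoint} if
$$
\alpha=K_{X/Y}-R_f+\{T\}+\beta,
$$
where $\beta$ is a nef class and $T$ is a closed positive $(1,1)$-current which is log canonical on some smooth fiber. The last condition means that, for local potentials $\psi$ of $T$ and every $c\in(0,1)$, the restriction of $e^{-c\psi}$ to this fiber is locally integrable.
\end{defn}

\begin{thm}[Main theorem]\label{thm-main}
Let $f:X\to Y$ be a K\"ahler fiber space and let $\alpha$ be an adjoint class. Assume that $\alpha|_F$ is pseudo-effective, where $F$ is a sufficiently general fiber. Then $\alpha$ is pseudo-effective. For every pseudo-effective $\gamma\in H^{1,1}(Y,\mathbb R)$, $0\leq p\leq d$ and $0\leq q\leq m$, we have
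\begin{multline}\label{eq-main}
\pp{(\alpha+f^*\gamma)^{p+q}}\cdot\omega^{d-p}\cdot f^*\eta^{m-q}\\
\geq \binom{p+q}{p}\bigl(\pp{(\alpha|_F)^p}\cdot\omega|_F^{d-p}\bigr)\bigl(\pp{\gamma^q}\cdot\eta^{m-q}\bigr).
\end{multline}
In particular,
$$
\nu(\alpha+f^*\gamma)\geq\nu(\alpha|_F)+\nu(\gamma),\qquad
\vol(\alpha+f^*\gamma)\geq\binom nm\vol(\alpha|_F)\vol(\gamma).
$$
\end{thm}

Taking $T=[D_X-(f^*D_Y)_{\red}]$ and $\gamma=K_Y+D_Y$ gives:

\begin{cor}\label{cor-log}
Let $f:X\to Y$ be a K\"ahler fiber space and let $\beta$ be a nef class on $X$. Let $D_X\geq(f^*D_Y)_{\red}$ be an $\mathbb R$-divisor such that $(F,D_X|_F)$ is log canonical. Then
$$
\nu(K_X+D_X+\beta)\geq\nu\bigl(K_F+(D_X+\beta)|_F\bigr)+\nu(K_Y+D_Y).
$$
\end{cor}

For a projective pair with a minimal model, $\nu$ and $\kappa_\sigma$ agree. Thus, granting \cite{oai-mm}, the projective case of Corollary \ref{cor-log} with $\beta=0$ contains \eqref{eq-fujino}.

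Our second theorem turns the inequality into an equality. A prime divisor is called {\em $f$-exceptional} if its image has codimension at least two. Let $\Delta$ be an $\mathbb R$-divisor on $X$. By Hironaka's flattening theorem there are a K\"ahler fiber space $f':X'\to Y'$ and log resolutions $\pi:X'\to X$ of $(X,\Delta)$ and $\sigma:Y'\to Y$ of $(Y,D_Y)$ such that $f\pi=\sigma f'$ and $\pi$ contracts every $f'$-exceptional divisor. We fix such a model and a K\"ahler form $\omega'$ on $X'$. If $f$ is equidimensional and $\Delta$ has snc support, we may take $f'=f$.

\begin{thm}[Addition formula]\label{thm-add}
Let $\Delta\geq0$ be an $\mathbb R$-divisor such that $(F,\Delta|_F)$ is log canonical, let $\beta$ be nef on $X$, and let $\gamma$ be pseudo-effective on $Y$. Put
$$
\xi=K_{X/Y}-R_f+\Delta+\beta+f^*\gamma,
$$
and assume that $p=\nu(\xi|_F)\geq0$. Define
$$
M=f'_*\bigl(\pp{(\pi^*\xi)^{p+1}}\cdot\omega'^{\,d-p}\bigr)\in H^{1,1}(Y',\mathbb R).
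$$
Then $M$ is pseudo-effective, $\xi-\delta\,\pi_*f'^*M$ is pseudo-effective for some $\delta>0$, and
$$
\nu(\xi)=\nu(\xi|_F)+\nu(M).
$$
Moreover, $\nu(M)$ is the maximum of $\nu(\lambda)$ over all $\lambda\in H^{1,1}(Y',\mathbb R)$ such that $\xi-\pi_*f'^*\lambda$ is pseudo-effective.
\end{thm}

This applies to $\xi=K_X+D_X+\beta$ whenever the right-hand side in Corollary \ref{cor-log} is not $-\infty$. The defect in that corollary is therefore exactly $\nu(M)-\nu(K_Y+D_Y)$. The class $M$ plays the role of Viehweg's determinant of a direct image \cite{viehweg}. The formula fails for general nef classes. We show this in Example \ref{ex}, together with the sharpness of Theorem \ref{thm-main}. We do not prove the addition formula for arbitrary currents $T$.

\begin{rem}
For projective varieties with base and fiber of general type, the volume inequality is Kawamata's product formula \cite{kawamata}. The pseudo-effectivity of transcendental relative adjoint classes is known in several cases (see \cite{paun,guenancia-conic,hacon-paun}). The closest analytic results are those of Li, P\u aun, Wang and Zhou \cite{lpwz} and of Liu and Wan \cite{liu-wan}. They prove that twisted K\"ahler--Einstein currents in big adjoint classes vary plurisubharmonically in smooth, respectively log smooth, families over a disk. Proposition \ref{prop-klt} is a global counterpart of their results. We prove it by a Schwarz lemma on the total space.
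\end{rem}

The two recent results on which our proofs depend are Tosatti's transcendental Morse inequality \cite{tosatti} and Trusiani's special Fujita approximations \cite{trusiani}. We use neither the minimal model program nor \cite{oai-iitaka,oai-mm,oai-abundance}.

The paper is organized as follows. Section \ref{sec2} collects facts on positive products and currents. Section \ref{sec3} proves Theorem \ref{thm-main}. Section \ref{sec4} proves Theorem \ref{thm-add} by a transcendental form of Viehweg's fiber product trick (see \cite{viehweg}, and \cite{cao-paun} for a metric version).

We assume $m,d\geq1$ from now on. For $m=0$ there is nothing to prove, and for $d=0$ the statements follow from the logarithmic ramification formula and the standard properties of positive products. We normalize $\int_Y\eta^m=1$, and put $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

\section{Preliminaries}\label{sec2}

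In this section $(X,\omega)$ is a compact K\"ahler manifold of dimension $n$. A {\em modification} is a bimeromorphic morphism from a compact K\"ahler manifold. We often omit pull-backs from the notation. For classes, $\xi\leq\xi'$ means that $\xi'-\xi$ is pseudo-effective. A {\em sufficiently general fiber} lies over a point outside a countable union of proper analytic subsets, which may depend on the data.

\begin{say}[Positive products]
A {\em minorant} of a class $\xi$ is a nef class $P=\pi^*\xi-E$ on a modification $\pi:X'\to X$, where $E$ is an effective $\mathbb Q$-divisor. We use the following standard properties of the classes $\pp{\xi^k}\in H^{k,k}(X,\mathbb R)$, defined for $\xi\geq0$ (see \cite{boucksom}, \cite[\S3]{bdpp} and \cite[\S1]{begz}). Here $H$ denotes a product of $n-k$ nef classes.
\begin{itemize}
\item[(P1)] The number $\pp{\xi^k}\cdot H$ is homogeneous of degree $k$ and nondecreasing in $\xi$. We have $\pp{\xi^k}=\lim_{\eps\downarrow0}\pp{(\xi+\eps\omega)^k}$, and $\pp{\xi^k}=\xi^k$ if $\xi$ is nef.
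\item[(P2)] If $\xi$ is big, there are K\"ahler minorants $P_j$ such that the direct images of $P_j^k$ converge to $\pp{\xi^k}$ for all $k$. If $\xi-E$ and $\xi-E'$ are minorants, so is $\xi-\min(E,E')$ on a suitable common modification.
\item[(P3)] If $\pi$ is a modification and $E\geq0$ is $\pi$-exceptional, then $\pp{(\pi^*\xi+E)^k}=\pp{(\pi^*\xi)^k}$, with direct image $\pp{\xi^k}$. Moreover, $\nu(\pi^*\xi+E)=\nu(\xi)$.
\item[(P4)] Let $S\in\xi$ be a positive current with absolutely continuous part $S_{\ac}$. If the factors of $H$ are closed semipositive forms, then $\int S_{\ac}^k\wedge H\leq\pp{\xi^k}\cdot H$.
\end{itemize}
The function $\vol(\xi)=\pp{\xi^n}$, extended by zero, is continuous and is positive exactly on big classes. If $P$ is nef on a modification $\pi$, then $\pi^*\pi_*P-P$ is the class of an effective exceptional divisor (the negativity lemma).
\end{say}

\begin{say}[Inequalities for nef classes]
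Intersection numbers of nef classes are nondecreasing in each factor. Let $H$ be a product of $n-2$ nef classes and put $Q(x,y)=x\cdot y\cdot H$. By the Hodge index theorem \cite{dinh-nguyen}, $Q$ is negative semidefinite on the orthogonal complement of any nef class $a$ with $Q(a,a)>0$. This gives the Khovanskii--Teissier log-concavity inequalities. It also gives, for nef $a,b,c$,
\begin{equation}\label{eq-hodge}
Q(a,a)\,Q(b,c)\leq2\,Q(a,b)\,Q(a,c).
\end{equation}
We need the reverse Khovanskii--Teissier inequality for nef classes as well (see \cite{popovici,lehmann-xiao}):
\begin{equation}\label{eq-rkt}
(a^n)(b^k\cdot c^{n-k})\leq\binom nk(a^{n-k}\cdot b^k)(a^k\cdot c^{n-k}).
\end{equation}
\end{say}

\begin{thm}[\cite{tosatti}]\label{thm-morse}
For nef classes $A,B$ on $X$ we have $\vol(A-B)\geq A^n-nA^{n-1}\cdot B$. The volume is of class $C^1$ on the big cone.
\end{thm}

\begin{thm}[{\cite[Theorem B]{trusiani}}]\label{thm-fujita}
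For every big class $\xi$ on $X$ there are modifications $\pi_j:X_j\to X$ and decompositions $\pi_j^*\xi=A_j+E_j$, with $A_j$ K\"ahler and $E_j$ an effective $\mathbb R$-divisor, such that
$$
A_j^n\to\vol(\xi),\qquad A_j^{n-1}\cdot K_{X_j/X}\to0 .
$$
\end{thm}

After further blow-ups and a small perturbation of $A_j$, we may assume that $E_j$, $K_{X_j/X}$ and the pull-back of a given divisor together have snc support. For nef $\zeta$ and real $t$ we have $\vol(\xi+t\zeta)\geq A_j^n+ntA_j^{n-1}\cdot\zeta$; for $t<0$ this is Theorem \ref{thm-morse}. Hence, by linearity and then by taking $\zeta=\xi$,
\begin{equation}\label{eq-orth}
nA_j^{n-1}\cdot\zeta\to\frac{d}{dt}\Big|_{t=0}\vol(\xi+t\zeta)\ \text{ for all }\zeta,\qquad A_j^{n-1}\cdot E_j\to0.
\end{equation}

The next lemma says that minorants which compute the volume compute the other positive products too.

\begin{lem}\label{lem-stab}
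Let $P_j=\xi-E_j$ be minorants of a big class $\xi$ with $P_j^n\to\vol(\xi)$.
\begin{itemize}
\item[(1)] We have $P_j^k\cdot\omega^{n-k}\to\pp{\xi^k}\cdot\omega^{n-k}$ for all $k$.
\item[(2)] If $G\subset X$ is a prime divisor and $\ord_GE=0$ for some minorant $\xi-E$, then $\ord_GE_j\to0$.
\end{itemize}
\end{lem}

\begin{proof}
Fix a minorant $\xi-E$. Put $P'_j=\xi-\min(E,E_j)$ and $G_j=E_j-\min(E,E_j)$, so that $P_j'=P_j+G_j$. We show by induction on $c$ that
\begin{equation}\label{eq-stab}
G_j\cdot P_j'^{\,a}\cdot P_j^b\cdot\omega^c\to0\qquad(a+b+c=n-1).
\end{equation}
For $c=0$ these numbers are nonnegative and their sum is $P_j'^{\,n}-P_j^n\to0$.

For the inductive step let $Q(x,y)=x\cdot y\cdot P_j'^{\,a}P_j^b\omega^c$ with $a+b+c=n-2$. By induction $Q(G_j,P'_j)$ and $Q(G_j,P_j)$ tend to $0$, and hence so does $Q(G_j,G_j)$. The numbers $Q(P_j',\omega)$ and $Q(\omega,\omega)$ are bounded. By log-concavity, $Q(P_j',P_j')$ is bounded away from $0$. The Cauchy--Schwarz inequality on the orthogonal complement of $P'_j$ now gives $Q(G_j,\omega)\to0$.

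By \eqref{eq-stab}, $(P_j'^{\,k}-P_j^k)\cdot\omega^{n-k}\to0$. Since $P'_j\geq\xi-E$ and the minorant $\xi-E$ is arbitrary, we get (1). The case $c=n-1$ gives (2).
\end{proof}

\begin{say}[Currents]
Let $S$ be a closed positive $(1,1)$-current on $X$. We use two forms of Demailly's regularization \cite{demailly}.
\begin{itemize}
\item[(D1)] There are currents $S_k\geq-\eps_k\omega$ in $\{S\}$ with analytic singularities, where $0<\eps_k\to0$. They are no more singular than $S$, and their Lelong numbers converge uniformly to those of $S$.
\item[(D2)] There is $C=C(X,\omega)$ with the following property. If the Lelong number of $S$ at $x$ is less than $c$, then $\{S\}+Cc\,\omega$ contains a positive current which is smooth near $x$.
\end{itemize}
For the theorems of Skoda and Ohsawa--Takegoshi we refer to \cite{demailly-book}. The latter has this local consequence. If $\psi$ is plurisubharmonic (psh) and $e^{-\psi}|_{\{z_1=0\}}$ is integrable near $0$, then $|z_1|^{-2c}e^{-\psi}$ is integrable near $0$ for every $c<1$.
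\end{say}

\begin{lem}[cf.~{\cite[\S2]{boucksom}}]\label{lem-sc}
Let $S_j\to S$ be weakly convergent positive $(1,1)$-currents on a complex manifold, and let $V$ be a complex subbundle of rank $r$ of the tangent bundle. Then $(S_{\ac}|_V)^r\geq\liminf(S_{j,\ac}|_V)^r$ almost everywhere.
\end{lem}

\begin{proof}
Trivialize $V$ locally, and let $h$ be a constant positive Hermitian matrix of determinant one. Then $\tr_h(S_j|_V)\geq r\det(S_{j,\ac}|_V)^{1/r}$ as measures. By Fatou's lemma, $\tr_h(S_{\ac}|_V)\geq r\liminf\det(S_{j,\ac}|_V)^{1/r}$ almost everywhere. Take the infimum over a countable dense set of $h$.
\end{proof}

\section{Subadditivity of the numerical dimension}\label{sec3}

In this section $f:X\to Y$ is a K\"ahler fiber space. We first recover the volume of the fiber from the total space. For line bundles on projective varieties this follows from Serre's theorems. In general we use the Morse inequality.

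\begin{prop}\label{prop-rel}
For every $\alpha\in H^{1,1}(X,\mathbb R)$ and a sufficiently general fiber $F$,
$$
\lim_{N\to\infty}N^{-m}\vol(\alpha+N\eta)=\binom nm\vol(\alpha|_F).
$$
\end{prop}

Applying this to $\alpha+\omega/k$ for all $k$, we see that the pseudo-effectivity of $\alpha|_F$ does not depend on the sufficiently general fiber.

\begin{proof}
For $s\in\mathbb Q$ put $\alpha_s=\alpha+s\omega$. Let $u(s)$ be the supremum of $P^d\cdot\eta^m$ over all minorants $P$ of all classes $\alpha_s+N\eta$ with $N\geq0$. Put $u(s)=0$ if there is none. The function $u$ is nondecreasing. We claim that
\begin{equation}\label{eq-u}
\lim_{N\to\infty}N^{-m}\vol(\alpha_s+N\eta)=\binom nm u(s).
\end{equation}
The lower bound follows from $(P+N'\eta)^n\geq\binom nmN'^mP^d\cdot\eta^m$ as $N'\to\infty$. For the upper bound, a minorant $P$ of $\alpha_s+N\eta$ satisfies $P\leq C\omega+N\eta$, with $C$ independent of $N$. So \eqref{eq-rkt} gives
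$$
(P^n)(\eta^m\cdot\omega^d)\leq\binom nm u(s)\,(C\omega+N\eta)^m\cdot\omega^d .
$$

For each $s$, choose a sequence of minorants computing $u(s)$. Take $F$ such that all these countably many minorants restrict to minorants on $F$. Put $v(s)=\vol(\alpha_s|_F)$. Then $u\leq v$, with equality when $\alpha_s$ is K\"ahler. We show that, for rational $\eps>0$,
\begin{equation}\label{eq-step}
v(s)-u(s-\eps)\leq v(s+\eps)-u(s).
\end{equation}
This is clear if $u(s)=0$. Otherwise $\alpha_s|_F$ is big. Let $P$ be one of the minorants chosen for $s$. Apply Theorem \ref{thm-morse} to $P+N'\eta$ and $\eps\omega$, and let $N'\to\infty$. By \eqref{eq-u} we obtain
\begin{align*}
u(s-\eps)&\geq P^d\cdot\eta^m-d\eps\,P^{d-1}\cdot\omega\cdot\eta^m\\
&\geq P^d\cdot\eta^m-d\eps\,\pp{(\alpha_s|_F)^{d-1}}\cdot\omega .
\end{align*}
By (P2), $d\eps\,\pp{(\alpha_s|_F)^{d-1}}\cdot\omega\leq v(s+\eps)-v(s)$. This proves \eqref{eq-step}.

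Choose an integer $s_1>0$ such that $\alpha_{s_1-1}$ is K\"ahler. Iterating \eqref{eq-step} with $\eps=1/k$ gives
$$
v(0)-u(0)\leq v(0)-u(-\eps)\leq v(s_1)-v(s_1-\eps).
$$
The right-hand side tends to $0$, so $v(0)=u(0)$.
\end{proof}

The following lemma is an integrated form of the Chern--Lu--Yau Schwarz lemma \cite{yau}. It keeps track of a cancellation between the Ricci and bisectional curvatures of $\eta$. We write $x_+=\max(x,0)$.

\begin{lem}\label{lem-schwarz}
There is $C_0>0$, depending only on $(Y,\eta)$, with the following property. Let $N\geq2mC_0$. Let $\Omega$ be a K\"ahler form and $\mathcal E$ a smooth semipositive $(1,1)$-form on a modification $X'$ of $X$ such that
$$
\Ric\Omega\geq-\Omega+N\eta+\Ric\eta-\mathcal E .
$$
Put $e=n\int\mathcal E\wedge\Omega^{n-1}$. Then there is a continuous function $w:X'\to[0,N]$ such that $\Omega\geq(N-w)\eta$ and
\begin{gather*}
\int(w-mC_0)_+\,\Omega^n\leq Ne,\\
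\int w\,\Omega^n\leq2C_0\int\bigl(m\,\Omega^n-nN\,\Omega^{n-1}\wedge\eta\bigr)+2Ne .
\end{gather*}
\end{lem}

\begin{proof}
We denote the map $X'\to Y$ by $f$. Let $\ell=\ell_1\geq\dots\geq\ell_m$ be the $m$ largest eigenvalues of $f^*\eta$ with respect to $\Omega$, and let $\tau=\sum\ell_i=\tr_\Omega\eta$. Fix $x$ with $\ell(x)>0$. Choose orthonormal bases $(e_i)$ at $x$ and $(u_i)$ at $f(x)$ such that $df(e_i)=\sqrt{\ell_i}\,u_i$ for $i\leq m$ and $df(e_i)=0$ for $i>m$. We identify $(1,1)$-forms with Hermitian quadratic forms.

Let $\vartheta$ be a local holomorphic $1$-form on $Y$ which, at $f(x)$, is dual to $u_1$ and has zero covariant derivative. At that point $\kappa=dd^c\log|\vartheta|^2_\eta$ is given by the curvature tensor of $\eta$. Hence $\sum_i\kappa(u_i)=\Ric\eta(u_1)$, and $|\kappa(u_i)|\leq C_0$ for a constant depending only on $\eta$.

The function $\log|f^*\vartheta|_\Omega^2-f^*\log|\vartheta|_\eta^2$ touches $\log\ell$ from below at $x$. By the Bochner formula, its Laplacian $\tr_\Omega dd^c$ at $x$ is at least
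$$
\Ric\Omega(e_1)-\sum_i\ell_i\kappa(u_i)\geq-1+N\ell+\sum_i(\ell-\ell_i)\kappa(u_i)-\tr_\Omega\mathcal E .
$$
Therefore, on $\{\ell>0\}$,
$$
\tr_\Omega dd^c\log\ell\geq N\ell-1-C_0(m\ell-\tau)-\tr_\Omega\mathcal E
$$
in the barrier sense, and so in the sense of distributions.

Let $a>0$. Compose $\log\ell$ with smooth convex functions which vanish on $(-\infty,\log a]$ and whose derivatives increase to the indicator function of $(\log a,\infty)$. Integrating over $X'$ gives
\begin{equation}\label{eq-level}
\int_{\{\ell>a\}}\bigl(N\ell-1-C_0(m\ell-\tau)\bigr)\,\Omega^n\leq e .
\end{equation}

Put $w=(N-1/\ell)_+$, so that $\Omega\geq(N-w)\eta$. Let $N_1=N-mC_0$. Then \eqref{eq-level} with $a=1/N_1$ gives $\int(N_1\ell-1)_+\Omega^n\leq e$. Since $(w-mC_0)_+\leq N(N_1\ell-1)_+$, the first estimate follows.

Next put $I=\int(N\ell-1)_+\Omega^n$. We use \eqref{eq-level} with $a=1/N$ and the inequality $m\ell\geq\tau$ to get
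$$
I\leq e+C_0\int(m\ell-\tau)\,\Omega^n\leq e+\frac{mC_0}{N}I+C_0\int\Bigl(\frac mN-\tau\Bigr)\Omega^n .
$$
Since $mC_0/N\leq1/2$ and $w\leq N(N\ell-1)_+$, the second estimate follows.
\end{proof}

\begin{prop}\label{prop-klt}
Let $\Delta$ be an $\mathbb R$-divisor with snc support and coefficients in $[0,1)$, and let $\beta$ be a K\"ahler form. Put $\alpha_0=K_{X/Y}+\Delta+\beta$, and assume that $v=\vol(\alpha_0|_F)>0$. Then $\alpha_0$ contains a closed current $S\geq[R_f]$ with $\int_XS_{\ac}^d\wedge\eta^m\geq v$.
\end{prop}

\begin{proof}
Fix a smooth form $\theta\in\alpha_0$. By the $\partial\bar\partial$-lemma there is a finite measure $\mu=|s_\Delta|^{-2}dV$, with $dV$ smooth and positive, such that
$$
\Ric\mu:=-dd^c\log\mu=-\theta+[\Delta]+\beta+\Ric\eta .
$$
Put $V(N)=\vol(\alpha_0+N\eta)$. By Proposition \ref{prop-rel}, $V(N)/N^m\to\binom nmv>0$.

We use the following compactness property twice. Let $\Phi_j$ be quasi-psh functions with $dd^c\Phi_j\geq-C\omega$, and assume that $\int e^{\Phi_j}\mu$ has a finite positive limit. Then $\sup\Phi_j$ is bounded. Hence a subsequence converges in $L^1$ and almost everywhere to a quasi-psh function $\Phi$, and $e^{\Phi_j}\mu\to e^\Phi\mu$ in $L^1$.

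\smallskip\noindent{\bf Step 1.} Fix $N\geq2mC_0$ with $V(N)>0$. We construct a quasi-psh function $\Phi_N$ and a measurable function $w_N:X\to[0,mC_0]$ such that
\begin{gather}
\theta+dd^c\Phi_N\geq-w_N\,\eta,\label{eq-a}\\
(\theta+N\eta+dd^c\Phi_N)_{\ac}^n\geq e^{\Phi_N}\mu,\qquad\int e^{\Phi_N}\mu=V(N),\label{eq-b}\\
\int w_N\,e^{\Phi_N}\mu\leq2C_0\bigl(mV(N)-NV'(N)\bigr).\label{eq-c}
\end{gather}

Take $\pi_j^*(\alpha_0+N\eta)=A_j+E_j$ as in Theorem \ref{thm-fujita}, and fix $j$ for the moment. We may assume that
$$
B=\sum b_iB_i=\pi_j^*\Delta-K_{X_j/X}-E_j
$$
has snc support. All $b_i$ are less than $1$. Choose a K\"ahler form $\Omega_0\in A_j$ and write $\theta+N\eta+dd^c\psi=\Omega_0+[E_j]$ on $X_j$. The measure $\mu'=e^\psi\pi_j^*\mu$ has the form $\prod|s_i|^{-2b_i}dV'$, where $s_i$ defines $B_i$ and $dV'$ is smooth and positive. It satisfies
$$
\Ric\mu'=-\Omega_0+N\eta+\Ric\eta+\beta+[B].
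$$

We smooth the divisor as in \cite{guenancia-stab}. For $0<t\leq1$ put $\mu'_t=\prod(|s_i|^2+t)^{-b_i}dV'$. By the Aubin--Yau theorem there is a K\"ahler form $\Omega_t=\Omega_0+dd^cu_t$ with $\Omega_t^n=e^{u_t}\mu'_t$. We have $\mu_t'\to\mu'$ in $L^r$ for some $r>1$, and $\int e^{u_t}\mu'_t=A_j^n$. So $\sup u_t$ is bounded, and $u_t$ is bounded uniformly in $t$ by \cite{kolodziej}.

Let $\theta_i$ be the curvature form of the metric used for $s_i$, and put $\chi_t=\sum_i t/(|s_i|^2+t)$. Then
$$
\theta_{i,t}:=\theta_i+dd^c\log(|s_i|^2+t)\geq\frac{t}{|s_i|^2+t}\,\theta_i\geq-C\chi_t\Omega_0
$$
with $C$ independent of $t$. Moreover,
$$
\Ric\Omega_t=-\Omega_t+N\eta+\Ric\eta+\beta+\sum b_i\theta_{i,t}.
$$
Hence Lemma \ref{lem-schwarz} applies to $\Omega_t$ with
$$
\mathcal E=\sum_{b_i<0}|b_i|\,\theta_{i,t}+C\Bigl(\sum|b_i|\Bigr)\chi_t\,\Omega_0\geq0 .
$$
The Chern--Levine--Nirenberg inequality bounds $\int\bigl|\log|s_i|\bigr|\,\Omega_0\wedge\Omega_t^{n-1}$ uniformly in $t$. Splitting the integral at $|s_i|^2=\sqrt t$ then shows that $\int\chi_t\,\Omega_0\wedge\Omega_t^{n-1}\to0$. Therefore
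$$
\limsup_{t\to0}\int\mathcal E\wedge\Omega_t^{n-1}\leq(K_{X_j/X}+E_j)\cdot A_j^{n-1}.
$$
The right-hand side tends to $0$ as $j\to\infty$, by Theorem \ref{thm-fujita} and \eqref{eq-orth}.

We can thus choose $t=t_j$ so that the error $e$ of Lemma \ref{lem-schwarz} and the norm $\|\Omega_t^n-e^{u_t}\mu'\|_{L^1}$ both tend to $0$ as $j\to\infty$. The function $u_t+\psi$ descends to a quasi-psh function $\Phi^j$ on $X$. We have
$$
\theta+N\eta+dd^c\Phi^j=\pi_{j*}(\Omega_t+[E_j])\geq(N-w^j)\eta,
$$
where $w^j$ is given by Lemma \ref{lem-schwarz}.

Pass to a subsequence such that $\Phi^j\to\Phi_N$, such that $\Omega_{t_j}^n\to e^{\Phi_N}\mu$ in $L^1$ and almost everywhere, and such that $w^j\to w_N$ weak-$*$ in $L^\infty$. Then \eqref{eq-a} holds, and \eqref{eq-b} follows from Lemma \ref{lem-sc}. Since $e^{\Phi_N}\mu$ is positive almost everywhere, the first estimate of Lemma \ref{lem-schwarz} gives $w_N\leq mC_0$. The second estimate and \eqref{eq-orth} give \eqref{eq-c}.

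\smallskip\noindent{\bf Step 2.} We let $N\to\infty$. Since $V(N)/N^m$ has a positive limit, $\limsup NV'(N)/V(N)\geq m$. Put $\Psi_N=\Phi_N-m\log N$. By \eqref{eq-c} there is a sequence $N\to\infty$ along which $\int w_Ne^{\Psi_N}\mu\to0$.

By \eqref{eq-a}, the currents $S_N=\theta+mC_0\eta+dd^c\Psi_N$ are positive. Passing to a subsequence, we get $\Psi_N\to\Psi$ with $\int e^\Psi\mu=\binom nmv$. Every weak-$*$ limit of $w_N$ vanishes. So \eqref{eq-a} gives $S:=\theta+dd^c\Psi\geq0$.

By \eqref{eq-b},
$$
e^{\Psi_N}\mu\leq N^{-m}(S_{N,\ac}+N\eta)^n=\binom nmS_{N,\ac}^d\wedge\eta^m+r_N,
$$
where $\|r_N\|_{L^1}=O(1/N)$ by (P4). We apply Lemma \ref{lem-sc} to $\ker df$ on the smooth locus of $f$, along a subsequence, and obtain
\begin{equation}\label{eq-limit}
e^\Psi\mu\leq\binom nmS_{\ac}^d\wedge\eta^m .
\end{equation}
In particular, $\int S_{\ac}^d\wedge\eta^m\geq v$.

\smallskip\noindent{\bf Step 3.} We show that $S\geq[R_f]$. By (P4), $\int S_{\ac}^d\wedge\eta'^m$ is bounded as $\eta'$ runs over the K\"ahler forms in $\{\eta\}$. By Yau's theorem, $\eta'^m$ is an arbitrary smooth positive volume form of mass one. So \eqref{eq-limit} gives $f_*(e^\Psi\mu)\leq C\eta^m$. Since $D_Y$ is snc, it follows that
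$$
\int_X|f^*s_{D_Y}|^{-2c}\,e^\Psi\mu<\infty\qquad(0<c<1).
$$

Let $G$ be a component of $f^*D_Y$ of multiplicity $a$, and let $b$ be the generic Lelong number of $S$ along $G$. Near a sufficiently general point of $G=\{z=0\}$ we can write $\Psi=b\log|z|^2+\Psi'$, where $\Psi'$ is quasi-psh with zero Lelong number at this point. By Skoda's theorem every power of $e^{-\Psi'}$ is integrable near the point. By H\"older's inequality, $|z|^{2r(b-ca)}$ is integrable there for all $r,c\in(0,1)$. Hence $b\geq a-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $\eps>0$ be rational and put $\alpha_\eps=\alpha+\eps\omega$. We first prove that
\begin{equation}\label{eq-full}
\alpha_\eps\geq0,\qquad\pp{\alpha_\eps^d}\cdot\eta^m\geq\vol(\alpha_\eps|_F).
\end{equation}

Choose $c\in(0,1)$ such that $(1-c)\{T\}+\beta+\eps\omega$ is K\"ahler. By the Ohsawa--Takegoshi theorem, the analytic set where $e^{-c\psi}$ is not locally integrable misses one fiber. Hence it does not dominate $Y$. Apply (D1) to $cT$, take a log resolution $\pi:X'\to X$, and perturb by a small exceptional divisor. This gives
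$$
\pi^*(\{T\}+\beta+\eps\omega)=G+\beta',
$$
where $\beta'$ is K\"ahler and $G$ is an effective $\mathbb R$-divisor. Moreover, $G-K_{X'/X}$ has snc support, and its coefficients along components dominating $Y$ are less than $1$.

Write $G-K_{X'/X}=\Delta+\Delta^{\mathrm v}-E$. Here the three divisors are effective without common components, $\Delta$ is horizontal, $\Delta^{\mathrm v}$ is vertical, and $E$ is $\pi$-exceptional. Put $\alpha_0=K_{X'/Y}+\Delta+\beta'$. Then $\alpha_0+\Delta^{\mathrm v}=\pi^*\alpha_\eps+E$. So the volume of $\alpha_0$ on a sufficiently general fiber is at least $\vol(\alpha_\eps|_F)>0$.

Let $S\in\alpha_0$ be given by Proposition \ref{prop-klt} for $f\pi$. Since $\pi_*R_{f\pi}=R_f$ and $\alpha$ contains the term $-R_f$, the comparison just made is to be read with this vertical term restored, that is,
$$
\alpha_0-R_{f\pi}+\Delta^{\mathrm v}=\pi^*\alpha_\eps+E+(\pi^*R_f-R_{f\pi})
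$$
on all of $X'$. The last divisor is vertical and $\pi$-exceptional. Hence $\pi_*(S-[R_{f\pi}]+[\Delta^{\mathrm v}])$ is a positive current in $\alpha_\eps$ with the same absolutely continuous part as $S$. Now (P4) gives \eqref{eq-full}.

It follows that $\alpha\geq0$ and that $\alpha_\eps$ is big. For each $\eps$ choose K\"ahler minorants $P_j$ of $\alpha_\eps$ as in (P2). They all restrict to minorants on a sufficiently general fiber $F$. By \eqref{eq-full}, $(P_j|_F)^d\to\vol(\alpha_\eps|_F)$. Lemma \ref{lem-stab} (1), applied on $F$, yields
\begin{equation}\label{eq-fiber}
\pp{\alpha_\eps^p}\cdot\omega^{d-p}\cdot\eta^m=\lim_j\,(P_j|_F)^p\cdot\omega^{d-p}=\pp{(\alpha_\eps|_F)^p}\cdot\omega^{d-p}.
\end{equation}

Let $Q$ be a minorant of $\gamma+\eps\eta$. On a suitable modification, $P_j+Q$ is a minorant of $\alpha+f^*\gamma+\eps(\omega+\eta)$. All mixed terms are nonnegative, so
$$
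(P_j+Q)^{p+q}\cdot\omega^{d-p}\cdot\eta^{m-q}\geq\binom{p+q}{p}\bigl((P_j|_F)^p\cdot\omega^{d-p}\bigr)\bigl(Q^q\cdot\eta^{m-q}\bigr).
$$
Let $j\to\infty$, take the supremum over $Q$, and let $\eps\to0$. This gives \eqref{eq-main}.
\end{proof}

We record a by-product for use in the next section.

\begin{cor}\label{cor-point}
Let $\alpha$ be adjoint and let $x$ be a point of a sufficiently general fiber $F$. Assume that $\alpha|_F$ has a minorant $\alpha|_F-E$ such that the image of $E$ does not contain $x$. Then, for every $\eps>0$, the class $\alpha+\eps\omega$ contains a positive current which is smooth near $x$.
\end{cor}

\begin{proof}
Let $\eps$ be rational, and let $P_j=\alpha_\eps-E_j$ be as in the preceding proof. Let $S_j\in\alpha_\eps$ be the direct image of the sum of $[E_j]$ and a K\"ahler form in $P_j$. Apply Lemma \ref{lem-stab} (2) to the exceptional divisor of the blow-up of $F$ at $x$ (to $x$ itself if $d=1$). It shows that the Lelong number of $S_j|_F$ at $x$ tends to $0$. The Lelong number of $S_j$ at $x$ is not larger. By (D2), the assertion holds for $2\eps$.
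\end{proof}

\section{Addition formula for log canonical pairs}\label{sec4}

In this section we prove Theorem \ref{thm-add}. Let $\overline W$ be the normalization of the main component of the $m$-fold fiber product $X\times_Y\dots\times_YX$. Let $W\to\overline W$ be a K\"ahler resolution, with projections $\pr_i:W\to X$ and $g:W\to Y$. For a class, form or divisor $\zeta$ on $X$, put $\widehat\zeta=\sum_i\pr_i^*\zeta$. For classes $\xi$ on $X$ and $\lambda$ on $Y$ we consider the condition
\begin{equation}\label{eq-star}
\widehat\xi-g^*\lambda+E\geq0\quad\text{for some effective $g$-exceptional $\mathbb R$-divisor }E.
\end{equation}
It does not depend on $W$, and it is preserved when $\xi$ is pulled back to a modification of $X$. We first prove \eqref{eq-star} for a multiple of $M$, and then descend to $X$.

\begin{lem}\label{lem-flat}
Let $V$ be a compact K\"ahler manifold. Let $Z\subset V\times Y$ be a subvariety such that $h:Z\to Y$ is flat, with irreducible general fiber $F$ of dimension $d$. We consider nef classes on $V\times Y$, restricted to $Z$.
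\begin{itemize}
\item[(1)] The direct image by $h$ of a product of $d+1$ nef classes is nef.
\item[(2)] Let $A$ be nef with $v=A^d\cdot F>0$, and put $\lambda=v^{-1}h_*A^{d+1}$. Then $A^{d+m}\leq v\lambda^m$.
\item[(3)] With $A$ and $\lambda$ as in {\rm(2)}, the class $\widehat A-c\lambda$ is pseudo-effective on a K\"ahler resolution of the $m$-fold fiber product of $Z$ over $Y$. Here $c>0$ depends only on $d$ and $m$.
\end{itemize}
\end{lem}

\begin{proof}
For a K\"ahler form $\Omega$, the current $h_*\Omega^{d+1}$ has continuous local potentials \cite{varouchas}. The direct image of a product of $d+1$ K\"ahler forms is dominated by such a current. It thus has zero Lelong numbers, and its class is nef by (D1). Passing to the limit gives (1).

Adding $\eps\eta$ to $A$ adds $(d+1)\eps\eta$ to $\lambda$. So we may assume that $\lambda$ is K\"ahler. The sequence $t_i=A^{d+i}\cdot\lambda^{m-i}$ is log-concave, and $t_0=t_1=v\lambda^m$. Hence $t_m\leq t_0$, which is (2).

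By flatness, the fiber product is irreducible and generically reduced, and it is the proper intersection of $Z^m$ with the inverse image of the diagonal of $Y^m$. Hence the direct image of $\prod\pr_i^*a_i$ in $Y$ is $\prod h_*a_i$, for all even classes $a_i$. Put $\hat t_i=\widehat A^{\,md+i}\cdot\lambda^{m-i}$. Expanding, we get
$$
\hat t_0=c_0v^m\lambda^m,\qquad\hat t_1=c_1v^m\lambda^m,\qquad\hat t_m\geq v^m\lambda^m,
$$
where $c_0,c_1>0$ depend only on $d$ and $m$. By log-concavity, $\hat t_{m-1}\leq c_0(c_1/c_0)^{m-1}\,\hat t_m$. Now Theorem \ref{thm-morse} gives (3).
\end{proof}

\begin{prop}\label{prop-upper}
Let $\xi$ be an adjoint class with $p=\nu(\xi|_F)\geq0$, and put $M=f_*(\pp{\xi^{p+1}}\cdot\omega^{d-p})$. Then $M\geq0$ and $\nu(\xi)\leq p+\nu(M)$. Moreover, \eqref{eq-star} holds with $\lambda=cM$ for some $c>0$.
\end{prop}

\begin{proof}
Choose minorants $P_j$ of $\xi+\omega/j$, on modifications $X_j$, such that the direct images of $P_j^i$ converge to $\pp{\xi^i}$ for all $i$. Choose modifications $\sigma_j:Y_j\to Y$ such that the strict transform $h_j:Z_j\to Y_j$ of $X_j\to Y$ is flat. By Lemma \ref{lem-flat}, the classes $H_{j,i}=h_{j*}(P_j^i\cdot\omega^{d+1-i})$ are nef. Put $M_j=H_{j,p+1}$. Then $\sigma_{j*}M_j\to M$, so $M\geq0$.

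Consider the bounded numbers
$$
a_{j,i}=P_j^i\cdot\omega^{d-i}\cdot\eta^m,\qquad b_{j,i}=H_{j,i}\cdot\eta^{m-1}.
$$
Letting $\eps\to0$ in \eqref{eq-fiber}, we see that $a_{j,i}\to\pp{(\xi|_F)^i}\cdot\omega^{d-i}$. In particular, $p$ does not depend on the sufficiently general fiber. This limit is positive for $i=p$ and zero for $i>p$.

If $p<d$, apply \eqref{eq-hodge} to $P_j,\eta,\omega$ with $H=P_j^p\cdot\omega^{d-p-1}\cdot\eta^{m-1}$. This gives $b_{j,p+2}\,a_{j,p}\leq2\,a_{j,p+1}\,b_{j,p+1}$. Since $P_j\leq C\omega$, it follows that $b_{j,i}\to0$ for all $i\geq p+2$. By the negativity lemma we also have $H_{j,i}\leq\sigma_j^*\sigma_{j*}H_{j,i}\leq Cb_{j,i}\,\eta$. Here and below, $C$ denotes positive constants independent of $j$ and $s$.

Fix $0<s\leq1$. Put $A=P_j+s\omega$, and define $v$ and $\lambda$ as in Lemma \ref{lem-flat}. We expand $A^d$ and $A^{d+1}$. For $j$ large in terms of $s$, we obtain
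\begin{equation}\label{eq-comp}
C^{-1}s^{d-p}\leq v\leq Cs^{d-p},\qquad C^{-1}M_j\leq\lambda\leq C(M_j+s\eta).
\end{equation}

Let $k=\nu(\xi)$. By Lemma \ref{lem-flat} (2),
$$
s^{n-k}\,P_j^k\cdot\omega^{n-k}\leq A^n\leq Cs^{d-p}(M_j+s\eta)^m .
$$
For each $\eps>0$ we have $M_j\leq\sigma_j^*(M+\eps\eta)$ for large $j$. Hence $\limsup M_j^i\cdot\eta^{m-i}\leq\pp{M^i}\cdot\eta^{m-i}$. Letting $j\to\infty$ gives $s^{n-k}\leq Cs^{n-p-\nu(M)}$ for all $s\in(0,1]$. Thus $k\leq p+\nu(M)$.

Finally, write $M_j=\sigma_j^*\sigma_{j*}M_j-G_j$, with $G_j$ effective and $\sigma_j$-exceptional. Pull $G_j$ back to a common model and push it forward to $W$. The result $E_j$ is effective and $g$-exceptional, and $E_j\leq g^*\sigma_{j*}M_j$. There are only finitely many $g$-exceptional prime divisors, so we may assume that $E_j$ converges. By Lemma \ref{lem-flat} (3) and \eqref{eq-comp}, for large $j$,
$$
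\widehat\xi+(s+1/j)\,\widehat\omega-c\,g^*\sigma_{j*}M_j+cE_j\geq0,
$$
where $c>0$ is independent of $j$ and $s$. Let $j\to\infty$ and then $s\to0$.
\end{proof}

The descent uses the adjoint form of $\xi$ once more. The difficulty is that a current given by \eqref{eq-star} may be singular along log canonical centers, so that no multiple of it can be added to the boundary. We show that such centers can be removed first.

\begin{prop}\label{prop-descent}
Let $\xi$ be as in Theorem \ref{thm-add}, and assume that $\Delta$ has snc support. Let $\pi:X\to X_0$ be a modification of a compact K\"ahler manifold which contracts all $f$-exceptional divisors. If \eqref{eq-star} holds, then $\pi_*(\xi-\delta f^*\lambda)\geq0$ for some $\delta>0$.
\end{prop}

\begin{proof}
We may replace $X$ by a modification, and $\xi$ and $\beta$ by their pull-backs. On such a modification, consider horizontal $\mathbb R$-divisors $B$ with snc support and coefficients in $[0,1]$ such that
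\begin{equation}\label{eq-B}
\alpha:=K_{X/Y}-R_f+B+\beta+f^*\gamma\leq\xi,\qquad(\alpha-\kappa\xi)|_F\geq0
\end{equation}
for some $\kappa>0$. On the original $X$, the horizontal part of $\Delta$ is one such divisor. A {\em center} is an irreducible component of an intersection of components of $\lfloor B\rfloor$ which dominates $Y$. We choose the modification and $B$ so that the number of centers is minimal.

\smallskip\noindent{\bf Step 1.} {\em There are no center $\Sigma$ and $c>0$ such that, for sufficiently general $F$, the class $\xi|_F$ contains a positive current with Lelong number at least $c$ along all of $\Sigma\cap F$.}

Otherwise, blow up $\Sigma$, and let $G$ be the exceptional divisor, or $\Sigma$ itself if it is a divisor. It has coefficient one in the crepant pull-back of $B$. Since $\Sigma$ dominates $Y$, the pull-back of $R_f$ is the corresponding divisor for the new fiber space. The class $\xi-cG$ is pseudo-effective on sufficiently general fibers. Lower the coefficient of $G$ by $\min(1,\kappa c/2)$. Then \eqref{eq-B} holds with $\kappa/2$ in place of $\kappa$. The new centers are the strict transforms of the old centers not contained in $\Sigma$. This contradicts minimality.

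\smallskip\noindent{\bf Step 2.} Let $Y^\circ\subset Y\setminus D_Y$ be a dense Zariski open set over which $X$ and all strata of $B$ are smooth. Choose $W\to\overline W$ to be projective and an isomorphism over $Y^\circ$. It carries a K\"ahler form $\omega_W$ in a class $\widehat\omega-E_0$, where $E_0$ is effective and vertical. Let $Z$ be a positive current in the class \eqref{eq-star}, and let $Z_k\geq-\eps_k\omega_W$ be given by (D1).

A {\em product stratum} is a connected component $\Theta$ of $\Sigma_1\times_{Y^\circ}\dots\times_{Y^\circ}\Sigma_m$, where each $\Sigma_i$ is a center or $X$. We claim that {\em the generic Lelong number of $Z$ along every product stratum is zero.}

Suppose that it equals $c>0$ along $\Theta$. Choose such a $\Theta$ with as many $\Sigma_i=X$ as possible. We may assume that $\Sigma_1\neq X$. Let $\Lambda$ be the component of $\Sigma_2\times_{Y^\circ}\dots\times_{Y^\circ}\Sigma_m$ over which $\Theta$ lies, with $\Lambda=Y^\circ$ if $m=1$. By the choice of $\Theta$, no $Z_k$ is singular along all of $X\times_{Y^\circ}\Lambda$.

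Let $F=f^{-1}(y)$ be sufficiently general, and let $C$ be a component of $\Sigma_1\cap F$. Over $Y^\circ$ the map $\Theta\to\Sigma_1$ is smooth and proper, hence surjective. So $C\times C'\subset\Theta$ for some component $C'$ of $\Lambda_y$. For sufficiently general $x'\in C'$, every $Z_k$ restricts to $F\times\{x'\}$. A weak limit of these restrictions is a positive current in $\xi|_F$ with Lelong number at least $c$ along $C$. Averaging over the components $C$ contradicts Step 1.

\smallskip\noindent{\bf Step 3.} Fix a positive current $T_Y\in\gamma$. Choose $y\in Y^\circ$ at which the potential of $T_Y$ is finite, and such that no $Z_k$ is singular along a whole component $C$ of the fiber over $y$ of a product stratum. This is possible by Step 2.

The positive currents $(Z_k+\eps_k\omega_W)|_C$ have bounded classes, and hence uniformly bounded Lelong numbers. Let $\psi_k$ be a local potential of $[\widehat B-\lfloor\widehat B\rfloor]+\delta(Z_k+\eps_k\omega_W)$. By Skoda's theorem and H\"older's inequality, there is $\delta>0$, independent of $k$, such that $e^{-\psi_k}|_C$ is locally integrable for every $C$.

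At a point of $g^{-1}(y)$, take the smallest $C$ through it. Apply the Ohsawa--Takegoshi theorem successively to the equations of the components of $\lfloor\widehat B\rfloor$ which cut out $C$. We find that
$$
T_k=[\widehat B]+m\,g^*T_Y+\delta(Z_k+\eps_k\omega_W)
$$
is log canonical on $g^{-1}(y)$. So $\alpha_k=K_{W/Y}-R_g+\{T_k\}+\widehat\beta$ is an adjoint class for $g$.

On a sufficiently general fiber $F^m$, the class $\alpha_k$ is the sum of the pull-backs of the big class $(\alpha+\delta\xi+\delta\eps_k\omega)|_F$. It therefore has a minorant whose divisor misses a general point $(x,\dots,x)$ of the diagonal. By Corollary \ref{cor-point}, $\alpha_k+\eps_k\omega_W$ contains a positive current which is smooth near such a point.

\smallskip\noindent{\bf Step 4.} We restrict this current to the diagonal. The canonical isomorphism over $Y^\circ$ gives
$$
K_{W/Y}-R_g=\sum_i\pr_i^*(K_{X/Y}-R_f)+\Gamma
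$$
for a vertical divisor $\Gamma=\Gamma^+-\Gamma^-$. We claim that every component of $\Gamma^+$ is $g$-exceptional or is contracted in $\overline W$.

Let $G$ be a prime divisor on $\overline W$ whose image is a prime divisor $P\subset Y$. Over a general point of $P$ the map $f$ is equidimensional. So a general point of $G$ maps under $\pr_i$ to a general point of a component of $f^*P$, of some multiplicity $a_i$. There $f$ has the form $(u_i,y',z_i)\mapsto(u_i^{a_i},y')$. Hence $\overline W$ has local coordinates $(u,y',z_1,\dots,z_m)$, in which $u_i$ is a constant multiple of $u^{a/a_i}$ and $a=\operatorname{lcm}(a_i)$. The coefficient of $G$ in $\Gamma$ is thus $0$ if $P\subset D_Y$. Otherwise it is
$$
a\Bigl(1-\frac1a-\sum_i\Bigl(1-\frac1{a_i}\Bigr)\Bigr)\leq0 .
$$
This proves the claim.

Let $\theta$ be a smooth form in the class
$$
\zeta_k=\alpha+\delta\xi-\frac\delta m f^*\lambda+(1+\delta)\eps_k\omega .
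$$
Add the vertical divisor $\Gamma^-+(1+\delta)\eps_kE_0$ to the current of Step 3. We obtain a positive current in $\widehat{\zeta_k}+\Gamma^++\delta E$. It gives a $\widehat\theta$-psh function $\Psi$ on $W\setminus\Supp(\Gamma^++E)$ which is not identically $-\infty$ on the diagonal.

Let $Y_2\subset Y$ be the union of the images of the $g$-exceptional divisors. Since $\overline W$ is normal, the claim shows that $\Psi$ is locally bounded above on the part of $\overline W$ over $Y\setminus Y_2$. Therefore $\frac1m\Psi(x,\dots,x)$ extends to a $\theta$-psh function on $X\setminus f^{-1}(Y_2)$. The set $\pi(f^{-1}(Y_2))$ has codimension at least two, and psh functions extend across such sets. Hence $\pi_*\zeta_k\geq0$.

Let $k\to\infty$ and use $\alpha\leq\xi$. We get $\pi_*\bigl((1+\delta)\xi-\frac\delta mf^*\lambda\bigr)\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-add}]
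Let $D_{Y'}$ be the union of $\sigma^{-1}(D_Y)$ and the exceptional divisor of $\sigma$. We use it to define $R_{f'}$. We have $K_{Y'}+D_{Y'}=\sigma^*(K_Y+D_Y)+G$, where $G$ is an effective integral divisor containing every component of $D_{Y'}$ not in $\sigma^{-1}(D_Y)$. Hence
$$
K_{X/Y}-R_f-\pi_*(K_{X'/Y'}-R_{f'})=(f^*D_Y)_{\red}+\pi_*f'^*G-\pi_*(f'^*D_{Y'})_{\red}
$$
is an effective vertical divisor. It follows that, for some effective $\pi$-exceptional divisor $E$,
$$
\xi':=\pi^*\xi+E=K_{X'/Y'}-R_{f'}+\Delta'+\beta+f'^*\sigma^*\gamma,
$$
where $\Delta'$ is effective. Its horizontal part has snc support and coefficients at most one. This is all that the proof of Proposition \ref{prop-descent} uses about the boundary.

The class $\xi'$ is adjoint for $f'$. Indeed, we can represent $\sigma^*\gamma$ by a positive current and choose a general fiber over a point where its potential is finite. By (P3), replacing $\pi^*\xi$ by $\xi'$ changes none of $p$, $M$ and $\nu(\xi)$. Propositions \ref{prop-upper} and \ref{prop-descent} now give
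$$
M\geq0,\qquad\nu(\xi)\leq p+\nu(M),\qquad\xi-\delta\,\pi_*f'^*M\geq0 .
$$

Conversely, let $\lambda\geq0$ satisfy $\xi-\pi_*f'^*\lambda\geq0$. Then $\pi^*\xi+E'\geq f'^*\lambda$ for some effective $\pi$-exceptional divisor $E'$. By (P1), (P3) and Theorem \ref{thm-main},
$$
\nu(\xi)=\nu(2\pi^*\xi+E+E')\geq\nu(\xi'+f'^*\lambda)\geq p+\nu(\lambda).
$$
Taking $\lambda=\delta M$ completes the proof.
\end{proof}

We end with examples which show the limits of the two theorems.

\begin{ex}\label{ex}
(1) Let $X=F\times Y$ with $F$ a torus. Let $\alpha$ be the pull-back of a constant semipositive form of rank $p$ on $F$, and let $\gamma=\eta$. Then \eqref{eq-main} is an equality. So its constant is optimal for all $p$ and $q$.

(2) Let $X=\mathbb P(\mathcal O\oplus L)$ over a curve, with $\deg L=1$. Let $C_-$ and $C_+$ be disjoint sections with $C_\pm^2=\pm1$. For $0<t\leq1$, put $T=(1+t)[C_-]+(1-t)[C_+]$. Then $K_{X/Y}+\{T\}=-tF$ is trivial on the fibers but is not pseudo-effective. So log canonicity cannot be weakened in Theorem \ref{thm-main}.

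(3) Let $X\subset\mathbb P^2\times\mathbb P^{2*}$ be the incidence variety, let $f$ be the second projection, and let $\xi=c_1(\mathcal O(1,0))$. Then $\xi$ is nef, $\nu(\xi)=2$ and $\nu(\xi|_F)=1$. No class on $\mathbb P^{2*}$ has numerical dimension one. So the addition formula fails for general nef classes, even when $f$ is smooth.
\end{ex}

\end{document}
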